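\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title[The Birch Bound in the Topological Tverberg Problem]
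{The Birch Bound in the Topological Tverberg Problem and its Failure for Skeleta, via Homogeneous Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all $r$ for which $rd+o(d)$ vertices force an $r$-fold intersection for continuous maps to $\R^d$ on a skeleton whose codimension is linear in~$d$: This happens if and only if $r$ or $r+1$ is a prime power or $2r+1$ is a prime. For the same $r$ we show that $r(d+1)-1$ vertices suffice on the whole simplex, which disproves the value of the topological Tverberg number conjectured by Blagojevi\'c, Frick and Ziegler.
\end{abstract}

\maketitle

\section{Introduction}

A continuous map from a simplicial complex to $\R^d$ is an \emph{almost $r$-embedding} if the images of $r$ pairwise disjoint faces never have a point in common. The \emph{topological Tverberg problem} asks for the least $N=N_r(d)$ such that the simplex $\Delta_N$ has no such map. For prime powers $r$ the answer is $(r-1)(d+1)$, by work of B\'ar\'any, Shlosman \& Sz\H{u}cs \cite{BSS} from 1981 and of \"Ozaydin \cite{Oz} from 1987. Since 2015 it is known that $N_r(d)$ is larger for all other $r$ and large~$d$. This was derived by Frick \cite{Frick} and Blagojevi\'c, Frick \& Ziegler \cite{BFZ} from the work of Mabillard \& Wagner \cite{MW1} and \"Ozaydin, with the constraint method of \cite{Gromov,BFZ14}; see \cite{AMSW} for lower dimensions. The paper \cite[Conj.\,5.5]{BFZ} ends with the conjecture that
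\begin{equation}\label{eq:conj}
N_r(d)=r(d+1)-1\qquad\text{if $r$ is not a prime power and $d>r$.}
\end{equation}
Avvakumov, Karasev \& Skopenkov \cite{AKS} have since proved a lower bound of about $\frac{r^2}{r+1}d$.

The upper bound in \eqref{eq:conj} says that $r(d+1)$ vertices suffice. We call it the \emph{Birch bound}, after the planar affine case \cite{Birch}. It is immediate if $r$ or $r+1$ is a prime power, and Frick \& Sober\'on \cite{FS} proved it in 2020 if $2r+1$ is a prime. (Their argument for general $r$ has a gap, as they report in a 2023 erratum.) Let us call $r\ge2$ \emph{exceptional} if
\[
r\text{ is a prime power,}\qquad\text{or }r+1\text{ is a prime power,}\qquad\text{or }2r+1\text{ is a prime.}
\]
The exceptional numbers have density zero, although the others only start at $34,38,45,55,\dots$

In Section~\ref{sec:exc} we show that for exceptional $r$ the Birch bound can be lowered by one. So \eqref{eq:conj} is false for every $d>r$ and infinitely many $r$, among them all $r\le33$ to which it applies.

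Our main result is that the list of exceptional numbers, which looks like a by-product of three particular proofs, has a geometric meaning. For these $r$, as in the Generalized Van Kampen--Flores Theorem of Sarkaria \cite{Sarkaria} and Volovikov \cite{Vol2}, a simplex with $rd+O(1)$ vertices always has $r$ intersecting faces of dimension at most $(1-\delta)d$, for a fixed $\delta>0$. We prove that this fails for \emph{every} other~$r$: However small $\delta$ is, for large $d$ the $(1-\delta)d$-skeleton of a simplex with $(r+\delta^2)d$ vertices has an almost $r$-embedding into~$\R^d$. Earlier constructions with this many vertices \cite{MW1,MW2,Skopenkov,AKS} are confined to the metastable range $\delta>\frac1{r+1}$. Ours uses no Whitney trick; it is prepared in Section~\ref{sec:ingr} and carried out in Section~\ref{sec:main}.

We do not decide whether the Birch bound holds on the \emph{whole} simplex when $r$ is not exceptional. In Section~\ref{sec:left} we show that the scheme proposed for this in \cite{FS} cannot be repaired, and we conjecture that the bound fails.

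\section{Exceptional multiplicities, and one vertex less}\label{sec:exc}

Throughout, $\Delta=\Delta_{n-1}\subset\R^n$ is the standard simplex with $n$ vertices. Two of its points lie in disjoint faces exactly if they are orthogonal. We call a set of $r$ pairwise orthogonal points a \emph{frame}, so an almost $r$-embedding is a continuous map that is constant on no frame. For real $k$ let $\Delta^{(k)}$ be the union of the faces of dimension at most~$k$, and let $N_r(d,k)\le\infty$ be the least $N$ such that $\Delta_N^{(k)}$ has no almost $r$-embedding into~$\R^d$. We write $W_q^{\oplus d}$ for the quotient of $(\R^d)^q$ by its diagonal, with the action of the symmetric group~$\Sym_q$.

For a graph $H$ on $[q]$ let $\Ind(H)$ be the complex of its stable sets. The join $\Ind(H)^{*n}$ consists of the nonnegative $n\times q$ matrices with total sum $1$ in which each row has stable support. Write the columns as $\lambda_ix_i$ with $x_i\in\Delta$. A map $f\colon\Delta\longrightarrow\R^d$ has the usual test map
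\[
\Phi\colon \Ind(H)^{*n}\longrightarrow W_q\oplus W_q^{\oplus d},\qquad (\lambda_ix_i)_i\longmapsto(\lambda_i,\lambda_if(x_i))_i .
\]
Where $\Phi$ takes a value $(0,w)$, all $\lambda_i$ equal $\frac1q$, the points $x_i,x_j$ are orthogonal for each edge $ij$ of~$H$, and $w_i=w_j$ implies $f(x_i)=f(x_j)$. We use the following Borsuk--Ulam theorem \cite{Oz,Vol1}: If $G=(\Z/p)^e$ acts linearly and without fixed points on $S^m$, then no $m$-connected free $G$-complex has an equivariant map to~$S^m$.

\begin{theorem}\label{thm:less}
Let $r\ge2$ and $d\ge1$. If $r+1$ is a prime power or $2r+1$ is a prime, then
\[
N_r(d)\le r(d+1)-2 .
\]
\end{theorem}

\begin{proof}
Let $n=r(d+1)-1\ge3$, and suppose that $f\colon\Delta\longrightarrow\R^d$ is an almost $r$-embedding.

First let $q=r+1=p^e$, and let $G=(\Z/p)^e$ act regularly on~$[q]$. The unit sphere $S$ of $W_q\oplus W_q^{\oplus d}$ has dimension~$n$. Fix a nonzero $u\in\R^d$, and let $s_i\in S$ be the direction of the vector $(0,w)$ with $w_i=u$ and $w_l=0$ for $l\ne i$. If $H$ is the complete graph without the edge $ij$, then $\Phi$ misses the closed rays through $s_i$ and~$s_j$, since a point on the first ray, say, would give a frame $\{x_l:l\ne i\}$ on which $f$ is constant. In particular, normalizing $\Phi$ gives a $G$-map
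\[
[q]^{*n}\longrightarrow S':=S\setminus\{s_1,\dots,s_q\}.
\]

We claim that this map vanishes on $H_{n-1}([q]^{*n})=\widetilde H_0([q])^{\otimes n}$. Let $\phi_{ij}(z)$ be the linking number of the image of a class $z$ with $s_i-s_j$. By Alexander duality it is enough to show that all $\phi_{ij}$ vanish. We have $\phi_{ij}=\phi_{il}+\phi_{lj}$. Moreover $\phi_{ij}(z)=0$ if $z$ is a tensor with a factor $e_j-e_i$, since then $z$ bounds in $\Ind(H)^{*n}$ for the graph $H$ above. Fix $i\neq j$ and consider a basis element $z=\bigotimes_{v=1}^n(e_{a_v}-e_i)$, with all $a_v\neq i$. We may assume that no $a_v$ equals~$j$. As $n>q-2$, two of the factors are equal, say to $e_l-e_i$. Let $z'$ arise by replacing one of the two by $e_j-e_i$. Then $\phi_{il}(z)$, $\phi_{il}(z')$, $\phi_{ij}(z')$ and $\phi_{lj}(z-z')$ are all zero, and so
\[
\phi_{ij}(z)=\phi_{lj}(z)=\phi_{lj}(z')=\phi_{ij}(z')=0 .
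\]

Both $[q]^{*n}$ and $S'$ are $(n-2)$-connected, so our map vanishes on $\pi_{n-1}$ too. Attach free orbits of $n$-cells to $[q]^{*n}$ to kill $\pi_{n-1}$, and extend the map into~$S'$. Then attach free orbits of $(n+1)$-cells to kill~$\pi_n$. The map extends into $S$, because $S'$ is contractible in~$S$. This contradicts the Borsuk--Ulam theorem.

Now let $q=2r+1$ be a prime. Following \cite{VZ,FS}, let $H$ join the elements of $\Z/q$ at cyclic distance less than~$r$. Then $\Ind(H)$ is a $q$-gon, so $\Ind(H)^{*n}=S^{2n-1}$. Let $L_a\subset W_q^{\oplus d}$ be the subspace given by $w_a=\dots=w_{a+r-1}$. The test map misses every $\{0\}\times L_a$.

We claim that the union $\Lambda$ of the unit spheres $S(L_a)$ is simply connected. Each $L_a$ is defined by the vanishing of $r-1$ consecutive ones among the $q$ differences $w_{i+1}-w_i$. An intersection of such spaces that leaves $t\geq 1$ differences unconstrained has dimension $(t-1)d$. Hence $\dim L_a\ge3$, $\dim(L_a\cap L_b)\ge2$, and $L_a\cap L_b\cap L_{b+1}\ne0$ for all $a,b$. By the nerve theorem \cite[Thm.\,6]{Bj}, $\Lambda$ is connected and has the same fundamental group as the nerve of the spheres. The triangles $\{a,b,b+1\}$ show that each edge $ab$ of the nerve is homotopic to the path $a,a+1,\dots,b$. So this group is generated by the loop $0,1,\dots,q-1,0$, and the case $(a,b)=(0,q-1)$ shows that this loop is trivial.

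Thus $S^{2n-1}*\Lambda$ is a $(2n+1)$-connected free $\Z/q$-complex. The equivariant map that sends $tx+(1-t)w$ to $t\Phi(x)-(1-t)(0,w)$ has no zero, and its target has dimension $2r(d+1)=2n+2$. This is again a contradiction.
\end{proof}

For $d=1$ the theorem is sharp. The next statement is the easy half of our characterization. It only combines \cite{Sarkaria,Vol2,FS} with the constraint method.

\begin{theorem}\label{thm:pos}
If $r$ is exceptional and $k\ge\frac{2r}{2r+1}d+1$, then $N_r(d,k)\le r(d+2)$.
\end{theorem}

\begin{proof}
The Generalized Van Kampen--Flores Theorem says that $N_q(d,k)\le(q-1)(d+2)$ for prime powers $q$ and $k\ge\lceil\frac{q-1}qd\rceil$. This covers the cases where $r$ or $r+1$ is a prime power. Let $q=2r+1$ be a prime and $n=r(d+2)+1$. Extend a given map on $\Delta^{(k)}$ to $f\colon\Delta\longrightarrow\R^d$. With the last graph $H$ above, the test map of $(f,\dist(\cdot,\Delta^{(k)}))$ has a zero on $S^{2n-1}$. Each vertex is used by at most two of the resulting points $x_1,\dots,x_q$, so one of them uses at most $2n/q\le k+1$ vertices. This point lies in $\Delta^{(k)}$, and hence all of them do.
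\end{proof}

\section{Three Ingredients}\label{sec:ingr}

A finite set $S\subset\Delta$ is \emph{framed} if it contains a frame. It is \emph{homogeneous} if some group of prime power order (possibly trivial) acts transitively on $S$ and preserves inner products. We will see that framed homogeneous sets are essentially the only obstacles to almost $r$-embeddings. Families of finite sets always carry the Hausdorff metric.

In this section $r$ is not a prime power. Call a graph on $q$ vertices \emph{special} if it contains an $r$-clique $I$ and has a transitive group $P$ of automorphisms of prime power order. Then $q$ is a prime power, so $r\nmid q$. For a stable set $A$ the average of $|gI\cap A|\le1$ over $g\in P$ is $r|A|/q$, and therefore
\begin{equation}\label{eq:alpha}
|A|\le\big\lfloor\tfrac{q-1}{r}\big\rfloor .
\end{equation}
The orthogonality graph of a framed homogeneous set is special, and the points that use a given vertex of $\Delta$ form a stable set in it. Hence
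\begin{equation}\label{eq:dim}
\text{the ordered framed homogeneous $q$-sets form a semialgebraic set of dimension}\le\big\lfloor\tfrac{q-1}r\big\rfloor n .
\end{equation}

By \emph{general position} we mean the following standard fact. Suppose that each point of a semialgebraic set $Y$ imposes, semialgebraically, more than $\dim Y$ independent linear conditions on the polynomial maps of some bounded degree. Then the maps that satisfy the conditions of some point of $Y$ are nowhere dense. For example, if $(M+1)k<Md$, then all fibers of a generic polynomial map $\Delta^{(k)}\longrightarrow\R^d$ of high degree have at most $M$ points.
\smallskip

\noindent
\textbf{Ingredient 1: Sets without symmetry cost a bounded number of dimensions.}
We rely on the following strengthening of \"Ozaydin's theorem \cite[Thm.\,2.2]{AKS}: \emph{If $m$ is not a prime power, then every finite free $\Sym_m$-complex has an equivariant map to $W_m^{\oplus2}\setminus\{0\}$.} The phenomenon behind it goes back to Conner \& Floyd~\cite{CF}.

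A \emph{slice} in a $G$-space is a pair $(U,P)$ of a subgroup $P$ and a $P$-invariant open set $U$ with $gU\cap U=\emptyset$ for all $g\notin P$.

\begin{lemma}\label{lem:slices}
For every orthogonal representation $V$ of a finite group $G$ there is a number $c$ with the following property. If $X$ is a compact metric free $G$-space, $\gamma\colon X\longrightarrow V$ is equivariant, and $\rho>0$, then $X$ is covered by the translates of at most $c$ slices $(U,P)$ such that $P$ has prime power order and $\gamma(U)$ lies within distance $\rho$ of the fixed space~$V^P$.
\end{lemma}

\begin{proof}
For each subgroup $P$ we choose a $P$-map $\psi_P\colon X\longrightarrow V_P$ to a representation without nonzero fixed vectors. If $P$ has prime power order, let $V_P=(V^P)^\perp$ and let $\psi_P$ be the projection of~$\gamma$. Otherwise embed $P$ regularly in $\Sym_{m}$, where $m=|P|$, and let $V_P=W_m^{\oplus2}$. By compactness $X$ has a $P$-map to some join $P^{*j}\subset\Sym_m^{*j}$, so the theorem just quoted gives a map $\psi_P$ without zeros. Once and for all, cover the unit sphere of $V_P$ by the translates of finitely many slices $(O,P')$ with $P'\subsetneq P$; small balls with the stabilizers of their centers will do.

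Start with the slice $(X,G)$. Given a slice $(U,P)$, output $(U\cap\{|\psi_P|<\rho\},P)$ if $P$ has prime power order. In any case, continue with the slices $(U\cap\{\psi_P\neq0,\ \psi_P/|\psi_P|\in O\},P')$. The groups get smaller, so the process ends after a number of steps that depends only on $G$ and~$V$. The translates of the output cover~$X$.
\end{proof}

\begin{theorem}\label{thm:break}
For every $M$ there is a number $C(M)$, independent of $n$, with the following property. Let $B$ be a compact metric space, and let $E\subseteq\Delta\times B$ be a closed set whose fibers $E_b\subset\Delta$ have at most $M$ points. Let $\cZ$ be a compact family of pairs $(Z,b)$ with $\emptyset\ne Z\subseteq E_b$, such that $Z$ lies in no homogeneous subset of~$E_b$. Then there is a continuous map $g\colon E\longrightarrow\R^{C(M)}$ that is nonconstant on $Z\times\{b\}$ for all $(Z,b)\in\cZ$.
\end{theorem}

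\begin{proof}
Call $T\subseteq E_b$ \emph{$\eps$-small} if there are points $x_1,\dots,x_q\in E_b$, with $q\le M$, and a transitive group $P\le\Sym_q$ of prime power order, such that $T$ lies within distance $\eps$ of $\{x_1,\dots,x_q\}$ and
\[
|\langle x_{\pi i},x_{\pi j}\rangle-\langle x_i,x_j\rangle|\le\eps\qquad\text{for all $\pi\in P$ and all $i,j$.}
\]
For some $\eps>0$ no member of $\cZ$ is $\eps$-small. Otherwise we would find, in the limit, a member $(Z,b)$ with $Z\subseteq\{x_1,\dots,x_q\}\subseteq E_b$, where the Gram matrix of the $x_i$ is $P$-invariant. The Gram matrix tells which $x_i$ coincide, so $P$ would act on the set $\{x_1,\dots,x_q\}$, making it homogeneous. Fix such an~$\eps$.

The \emph{cost} of a compact set $B'\subseteq B$ is the least number of continuous functions on $E$ that are jointly nonconstant on each member of $\cZ$ over~$B'$. Since $\cZ$ is compact, the same functions then work over a neighborhood of~$B'$. The cost is subadditive under unions.

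Let $\rho_i=4^{-i}\eps/8$ for $0\le i\le\binom M2$, and let $B_i$ be the set of $b$ for which no two points of $E_b$ have their distance in $[\rho_i,2\rho_i]$. These sets are open and cover~$B$. So it suffices to bound the cost of a compact subset $B'$ of one~$B_i$. Put $\rho=\rho_i$. For $b\in B'$, having distance less than $\rho$ is an equivalence relation on~$E_b$. Call its classes \emph{clusters}, and let $\nu(b)\le M$ be their number. If $b'\in B'$ is close to $b$, then $E_{b'}$ lies in a small neighborhood of~$E_b$, and proximity maps the clusters of $E_{b'}$ injectively to those of~$E_b$. So the sets $\{\nu\ge m\}$ are closed, and over $\{\nu=m\}$ the clusters form an $m$-sheeted covering space. Once a neighborhood of $\{\nu\ge m+1\}$ has been dealt with, what remains of $\{\nu\ge m\}$ is a compact subset of $\{\nu=m\}$. Thus we may assume that $\nu=m\geq1$ on~$B'$.

Let $X$ be the space of points $b\in B'$ together with a numbering of the clusters of~$E_b$. It is a compact free $\Sym_m$-space. There is an equivariant map $\gamma\colon X\longrightarrow\R^{m\times m}$ such that $|\gamma_{ij}-\langle x,x'\rangle|\le3\rho$ whenever $x$ and $x'$ lie in the clusters numbered $i$ and~$j$. Indeed, near a given $b$ we can use the Gram matrix of fixed representatives of the clusters of $E_b$, and a partition of unity on $B'$ glues these choices.

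Apply Lemma~\ref{lem:slices}. For each of its slices $(U,P)$ and each orbit $O$ of $P$ on $[m]$, let $A$ be the set of all $(x,b)$ such that some numbering in $U$ over $b$ gives the cluster of $x$ a number in~$O$. These at most $cm$ sets form an open cover of $E\cap(\Delta\times B')$. Two numberings in $U$ over the same $b$ differ by an element of~$P$. So a nonempty fiber $A_b$ is the union of the clusters that a single numbering assigns to~$O$. Inner products of representatives of these clusters change by at most $3\rho+2\rho+3\rho\le\eps$ under~$P$. Hence $A_b$ is $\eps$-small, and $A$ contains no member of~$\cZ$. For each $A$ take a continuous function on $E$ that over $B'$ is positive exactly on~$A$. These functions show that $B'$ has cost at most~$cm$.
\end{proof}

\noindent
\textbf{Ingredient 2: Rules yield maps, one coordinate at a time.}
Let $\cF$ be a compact family of finite subsets of~$\Delta$. A \emph{rule} on $\cF$ with $d$ coordinates is a continuous map
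\[
F\colon\widetilde\cF:=\{(x,S):x\in S\in\cF\}\longrightarrow\R^d
\]
such that $F(\cdot,S)$ is nonconstant for every $S\in\cF$. By compactness, a small perturbation of a rule is a rule. We want to remove the dependence on~$S$.

The next theorem plays the role of the metastable theorem of Mabillard \& Wagner \cite{MW2} and Skopenkov \cite{Skopenkov}. Its basic step, transferring a function from a set of multiple points to the domain, is familiar from the problem of lifting generic maps to embeddings; see Melikhov~\cite{Melikhov}.

\begin{theorem}\label{thm:real}
Let $\cS$ be the family of framed homogeneous subsets of $\Delta^{(k)}$ with at most $M$ points, and suppose that
\begin{equation}\label{eq:meta}
\tfrac{q-1}{r}\,n+k<q(d-1)\qquad\text{for }1\le q\le M .
\end{equation}
The family $\cS$ is compact. If it has a rule with $d$ coordinates, then some continuous map $\Delta^{(k)}\longrightarrow\R^d$ is constant on no member of~$\cS$.
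\end{theorem}

\begin{proof}
For $q\le M$ and a transitive group $P\le\Sym_q$ of prime power order, consider the $q$-tuples in $\Delta^{(k)}$ that contain a frame and have a $P$-invariant Gram matrix. These finitely many compact sets of tuples together map onto~$\cS$, so $\cS$ is compact. In each such tuple all points occur equally often. Hence the vector $\mu(S)$ of the averages over $S$ of all monomials of degree at most $2M$ depends continuously on $S\in\cS$. It determines $S$, by interpolation. So the polynomials in $(x,\mu(S))$ are dense among the continuous functions on~$\widetilde\cS$.

Suppose that $F=(F_1,\dots,F_d)$ is a rule in which $F_1,\dots,F_{j-1}$ do not depend on~$S$. We achieve the same for~$F_j$. After a perturbation, $F_1,\dots,F_{j-1}$ are generic polynomials of high degree in~$x$, and $F_{j+1},\dots,F_d$ are generic polynomials of high degree in $(x,\mu(S))$. Let $\cZ\subseteq\cS$ be the compact family of the sets on which these $d-1$ coordinates are all constant.

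Then distinct members of $\cZ$ are disjoint. To see this, consider the pairs $S,S'\in\cS$ with $S\cap S'\ne\emptyset$, $|S|=q$, and $|S'\setminus S|=t\ge1$. By \eqref{eq:dim} they form a set of dimension at most $\frac{q-1}rn+tk$. To be constant on both $S$ and $S'$ imposes at least $q-1+t$ independent linear conditions on a coordinate of either kind. By \eqref{eq:meta}, whose case $q=1$ reads $k<d-1$, we have
\[
\tfrac{q-1}rn+tk<(q-1+t)(d-1).
\]
So general position excludes such pairs from~$\cZ$.

Consequently $(x,S)\longmapsto x$ embeds the compact space $\widetilde\cZ$ into~$\Delta^{(k)}$. By Tietze's theorem there is a continuous function $f_j$ on $\Delta^{(k)}$ with $f_j(x)=F_j(x,S)$ for all $(x,S)\in\widetilde\cZ$. Replace $F_j$ by~$f_j$. Nothing has changed on the members of $\cZ$, and on any other set one of the remaining coordinates is nonconstant. So we still have a rule. After $d$ steps it does not depend on~$S$.
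\end{proof}

\noindent
\textbf{Ingredient 3: Constructing rules when \emph{r} is not exceptional.}
For $n$ slightly larger than $rd$, the dimension count \eqref{eq:dim} disposes of the $q$-sets unless $q=ar+1$. The values $a=1$ and $a=2$ are behind the exceptional cases. We now show that larger $a$ give nothing new. The linear algebra is modeled on Padberg's for minimally imperfect graphs \cite{Padberg}.

\begin{lemma}\label{lem:graph}
Let $H$ be a special graph on $q=ar+1$ vertices.
\begin{enumerate}[\rm(i)]
\item If $a\ge3$, then $\Ind(H)$ has no nonzero $(a-1)$-dimensional cycle over any field.
\item If $a=2$, then $H$ is complete or the complement of a $q$-cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be an $r$-clique and $P$ a transitive $p$-group of automorphisms. The permutation module $\F_p^q$ is a quotient of the local ring $\F_p[P]$, so all vectors in a proper submodule have coordinate sum zero. Since $p\nmid r$, the indicator vectors of the cliques $gI$ span~$\F_p^q$. Hence $q$ of them form the rows of a matrix $Q$ that is invertible over~$\R$, and $Q\one=r\one$.

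Let $A$ be a stable set of size~$a$. The $0/1$-vector $Q\one_A$ is not $\one$, since $\one_A\ne\frac1r\one$. The same holds for all translates $gA$, and the average coordinate sum of the vectors $Q\one_{gA}$ is $ra=q-1$. So $Q\one_A=\one-e_i$ for some~$i$. It follows that \emph{the indicator vectors of the stable sets of size $a$ are linearly independent.}

(i) A nonzero $(a-1)$-cycle therefore has at most as many facets as vertices, so one of its vertices $v$ lies in at most $a$ of its facets. The link of $v$ is a nonzero $(a-2)$-cycle with at most $a$ facets, which must be the boundary of a simplex with $a$ vertices. As $a\ge3$, these vertices are pairwise nonadjacent in~$H$. Together with $v$ they form a stable set of size $a+1$, contrary to~\eqref{eq:alpha}.

(ii) The complement of $H$ is vertex-transitive with at most $q$ edges, and $q$ is odd. So it has no edges, or it is a disjoint union of odd cycles. In the second case there is only one cycle, since $I$ is a stable set of size $\frac{q-1}2$ in it.
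\end{proof}

\begin{lemma}\label{lem:ext}
Let a finite group $G$ act on a finite complex $Y$, freely outside an invariant subcomplex $Y'$, and let $V$ be a representation of dimension $m\ge3$. If $H^j(Y,Y';\F)=0$ for all fields $\F$ and all $j\ge m$, then every equivariant map $Y'\longrightarrow V\setminus\{0\}$ extends equivariantly to~$Y$.
\end{lemma}

\begin{proof}
The obstructions lie in groups $H^j_G(Y,Y';A)$ with $j\ge m$. For $A=\Z[G]$ such a group equals $H^j(Y,Y';\Z)=0$, so it vanishes for all free modules. Any $A$ is a quotient of a free module, with kernel $A'$, say. Then $H^j_G(Y,Y';A)$ embeds into $H^{j+1}_G(Y,Y';A')$, and descending induction on $j$ shows that all these groups vanish.
\end{proof}

\begin{theorem}\label{thm:rule}
Suppose that $r$ is not exceptional. Let $M\ge1$, and let $0<\eps<\frac14$ with $\eps\le\frac rM$. If $d$ is sufficiently large and $n\le(r+\eps)d$, then the family $\cF_M$ of all framed subsets of $\Delta$ with at most $M$ points has a rule with $d$ coordinates.
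\end{theorem}

\begin{proof}
We start on the empty family $\cF_0$ with $d-M\,C(M)$ coordinates, and pass from $\cF_{q-1}$ to $\cF_q$ at the price of $C(M)$ further coordinates. So let $F$ be a rule on $\cF_{q-1}$ with $d'\ge d-M\,C(M)$ coordinates, where $q\le M$.

Let $X\subseteq\Delta^q$ be the space of tuples that contain a frame, and let $D\subseteq X$ consist of those with a repeated entry. The rule $F$ defines an $\Sym_q$-map $D\longrightarrow(\R^{d'})^q$ that misses the diagonal.
\smallskip

\noindent\emph{Claim. This map extends, equivariantly and still missing the diagonal, to a closed invariant subset of $X$ that contains all orderings of all framed homogeneous $q$-sets.}
\smallskip

Granting this, extend further to an equivariant map $X\longrightarrow(\R^{d'})^q$, by Tietze's theorem and averaging. It descends to a continuous map $\widetilde\cF_q\longrightarrow\R^{d'}$. The sets on which this map is constant form a compact family of $q$-sets that are not homogeneous. Theorem~\ref{thm:break}, with $B=\cF_q$ and $E=\widetilde\cF_q$, supplies $C(M)$ coordinates that turn it into a rule.

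It remains to prove the claim. Only the component in $W_q^{\oplus d'}\setminus\{0\}$ matters, as the diagonal component always extends. We may assume that $q\ge r$ is a prime power, and so $q\ge r+2$. For a graph $H$ let $X_H$ be the space of tuples in $\Delta$, indexed by the vertices of $H$, that are orthogonal along the edges of~$H$.
\smallskip

\emph{Case 1: $q\ne2r+1$.} Let $Y$ be the union of the polyhedra $X_H$ for all special graphs $H$ on~$[q]$, and put $h=\lfloor\frac{q-2}r\rfloor$. Call a graph $H$ \emph{thin} if $\Ind(H)$ has dimension at most $h$ and has no nonzero $h$-cycle over any field. The special graphs on $[q]$ are thin: Use Lemma~\ref{lem:graph}(i) if $q\equiv1 \pmod r$, and \eqref{eq:alpha} otherwise. Thin graphs remain thin if we delete vertices or add edges. They also remain thin if we identify two nonadjacent vertices, as the new vertex lies in no $h$-face.

Let $\cd U$ be the top degree in which a space $U$ has compactly supported cohomology over some field. If $U$ is a union of $s$ closed sets, all of whose intersections have $\cd\le c$, then $\cd U\le c+s-1$ by Mayer--Vietoris. For closed $U'\subseteq U$ we have $\cd(U\setminus U')\le\max(\cd U,\cd U'+1)$.

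For a thin graph $H$ on $m$ vertices we now compare $X_H$ with a join, as Babson \& Kozlov do in~\cite{BK}. Let $\Gamma(H)\subseteq\R^m$ be the cone of nonnegative vectors with stable support. Its one-point compactification is the suspension of $\Ind(H)$. So $\cd\Gamma(H)\le h$, and $\cd\Gamma(H)^n\le hn$ by the K\"unneth formula. Removing from $\Gamma(H)^n$ the $m$ closed sets $\Gamma(H-i)^n$, whose intersections are of the same form, leaves $X_H\times(0,\infty)^m$. This space thus has $\cd\le hn+m$, which means that $\cd X_H\le hn$.

Now $Y$ is the union of the sets $X_H$, and $Y\cap D$ is the union of the sets $X_H\cap\{x_i=x_j\}$. Each nonempty intersection of such sets is homeomorphic to $X_{H'}$ for a thin graph~$H'$. Therefore $H^j(Y,Y\cap D;\F)=0$ for $j>hn+c$, where $c$ depends only on~$M$. Since
\[
hn\le(q-2)\big(1+\tfrac\eps r\big)d\le\big(q-1-\tfrac2M\big)d ,
\]
we have $hn+c<(q-1)d'$ for large~$d$. Lemma~\ref{lem:ext} gives the extension to $D\cup Y$.
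\smallskip

\emph{Case 2: $q=2r+1$.} Here $q$ is odd and \emph{not} a prime. Index the tuples by~$\Z/q$. Let $X_0$ be the space of pairwise orthogonal tuples. Let $T$ be the space of tuples with a rotation-invariant Gram matrix in which $x_i$ is orthogonal to all $x_j$ with $j\ne i,i\pm1$. Then $T$ is invariant under the dihedral group $G$ of order $2q$. Both spaces are compact, semialgebraic and disjoint from~$D$, with $\dim X_0<n$ and $\dim T<2n$. By Lemma~\ref{lem:graph}(ii), and since the only transitive subgroup of $G$ of odd order is~$\Z/q$, all orderings of framed homogeneous $q$-sets lie in $X_0\cup\Sym_qT$. So any equivariant map from this space to $S(W_q^{\oplus d'})$ proves the claim.

We argue as \"Ozaydin \cite{Oz} does. The Euler class of $W_q^{\oplus2}$ in $H^{4r}(G;\Z)$ vanishes on a reflection subgroup, which has a fixed vector. On $\Z/q$, where $W_q$ is the sum of the characters $1,\dots,r$, it is $(r!)^2$ times a generator. This is zero as well, because $(r!)^2\equiv\pm(q-1)!\equiv0\pmod q$. The class thus vanishes on the Sylow subgroups, and so it is zero. Hence there is a $G$-map from the $4r$-dimensional complex $G^{*(4r+1)}$ to $S(W_q^{\oplus2})$. Let $j=\lfloor d'/2\rfloor$. As $\eps<\frac14$, we have $2n\le(4r+1)j$ for large $d$, and by taking joins we get $G$-maps
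\[
T\longrightarrow G^{*(4r+1)j}\longrightarrow S(W_q^{\oplus 2j})\subseteq S(W_q^{\oplus d'}).
\]
For large $d$ the last sphere is $n$-connected. So there is an $\Sym_q$-map from $X_0$ to it, and on $T\cap X_0$ the two maps are $G$-homotopic. By homotopy extension we may assume that they agree there. The nonorthogonal pairs of a tuple in $T\setminus X_0$ form exactly the $q$-cycle, so $\pi T\cap T\subseteq X_0$ for $\pi\in\Sym_q\setminus G$. The two maps therefore extend to an $\Sym_q$-map on $X_0\cup\Sym_qT$.
\end{proof}

\section{Counterexamples to the Birch Bound for Skeleta}\label{sec:main}

Ingredient 3 provides a rule, Ingredient 2 turns it into a map that separates the framed homogeneous sets, and Ingredient 1 then separates all frames.

\begin{theorem}\label{thm:main}
Suppose that neither $r$ nor $r+1$ is a prime power and that $2r+1$ is not a prime. Let $0<\delta\le\frac13$. Then for all sufficiently large $d$ the $(1-\delta)d$-skeleton of the simplex with $\lceil(r+\delta^2)d\rceil$ vertices has an almost $r$-embedding into~$\R^d$. Thus
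\[
N_r\big(d,(1-\delta)d\big)\ge(r+\delta^2)d .
\]
\end{theorem}

\begin{proof}
Put
\[
k=(1-\delta)d,\qquad n=\lceil(r+\delta^2)d\rceil,\qquad M=\lceil2/\delta\rceil,\qquad \eps=2\delta^2,\qquad d'=d-C(M).
\]
Then $\eps<\frac14$, and $M\eps/r\le6\delta/r<\delta/2$ since $r\ge34$. For large $d$ we have $n\le(r+\eps)d'$. So Theorem~\ref{thm:rule} gives a rule with $d'$ coordinates on $\cF_M$, and hence on its subfamily~$\cS$. For $q\le M$ and large $d$,
\[
\tfrac{q-1}rn+k\le(q-1)d'+\tfrac\delta2d+(1-\delta)d<q(d'-1).
\]
By Theorem~\ref{thm:real} some continuous map $f\colon\Delta^{(k)}\longrightarrow\R^{d'}$ is constant on no member of~$\cS$. This property survives small perturbations. As $(M+1)k\le(M-1)d<Md'$, general position lets us assume that all fibers of $f$ have at most $M$ points.

Let $E\subseteq\Delta\times f(\Delta^{(k)})$ be the graph of $f$, and let $\cZ$ be the compact family of frames that lie in a fiber. A homogeneous subset of a fiber cannot contain a frame, since it would belong to~$\cS$. So Theorem~\ref{thm:break} gives a map $g\colon\Delta^{(k)}\cong E\longrightarrow\R^{C(M)}$ such that $(f,g)\colon\Delta^{(k)}\longrightarrow\R^d$ is constant on no frame.
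\end{proof}

Together with Theorem~\ref{thm:pos} this gives the characterization.

\begin{corollary}\label{cor:dich}
For an integer $r\ge2$ the following are equivalent:
\begin{enumerate}[\rm(i)]
\item There is a $\delta>0$ such that $N_r(d,(1-\delta)d)\le rd+o(d)$ as $d\to\infty$.
\item One of $r$ and $r+1$ is a prime power, or $2r+1$ is a prime.
\end{enumerate}
\end{corollary}

\begin{remark}
Extend the map of Theorem~\ref{thm:main} to the whole simplex and add the distance to the skeleton as a last coordinate. The result is a map from a simplex with $\lceil(r+\delta^2)d\rceil$ vertices to $\R^{d+1}$ for which $r$ pairwise disjoint faces can have intersecting images only if \emph{each} of them has dimension greater than $(1-\delta)d$. In contrast, a Tverberg partition of $(r-1)(d+2)+1$ points in $\R^{d+1}$ always has a part of dimension at most $\frac{r-1}r(d+1)$.
\end{remark}

\section{What is left of the Birch bound?}\label{sec:left}

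For a fixed relative codimension the Birch bound can be off by much more than $\delta^2d$. Ingredient 1 alone already determines the true constant in the following range.

\begin{theorem}
Suppose that $r$ is not a prime power. Let $q_1$ be the least prime power above~$r$, let $q_2$ be the least prime power above~$2r$, and assume that $q_2$ is a prime less than~$3r$. Then
\[
N_r\Big(d,\tfrac{q_2-1}{q_2}d+1\Big)=\min\Big(q_1-1,\tfrac{q_2-1}2\Big)\,d+O(1)\qquad\text{as }d\to\infty.
\]
\end{theorem}

\begin{proof}
Let $k=\frac{q_2-1}{q_2}d+1$, and let $\beta$ be the minimum. The upper bound follows from the Generalized Van Kampen--Flores Theorem for $q_1$ and from Theorem~\ref{thm:pos} for the multiplicity $\frac{q_2-1}2\ge r$.

For the lower bound put $M=q_2$, $d'=d-C(M)$ and $n=\beta d'-1$, and take a generic polynomial map $\Delta^{(k)}\longrightarrow\R^{d'}$ of high degree. For large $d$ we have $(M+1)k<Md'$, so its fibers have at most $M$ points. Every prime power $q$ with $r<q\le M$ satisfies $\lfloor\frac{q-1}r\rfloor n<(q-1)d'$. So by \eqref{eq:dim} no fiber contains a framed homogeneous set. Theorem~\ref{thm:break} completes the map to an almost $r$-embedding into~$\R^d$, as before.
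\end{proof}

For example, $N_{34}(d,\frac{70}{71}d+1)=35d+O(1)$. The constant lies strictly between the value $34$ of the Birch bound and the value $36$ that comes from the next prime power.

The approach of Frick \& Sober\'on \cite[Sec.\,4]{FS} to the whole simplex uses a number of points that grows with~$d$, so Theorem~\ref{thm:main} does not rule it out. It calls for a prime $p$ and a $\Z/p$-invariant complex $\Sigma$ on the vertex set $\Z/p$, with $r$ pairwise nonadjacent vertices, such that every equivariant map $\Sigma^{*(r(d+1)+1)}\longrightarrow W_p^{\oplus(d+1)}$ has a zero.

\begin{theorem}
If $r$ is not exceptional and $d$ is sufficiently large, then there is no such pair $(p,\Sigma)$.
\end{theorem}

\begin{proof}
Let $I$ be the set of the $r$ nonadjacent vertices; note that $p>r$. Let $H$ be the union of the cliques on the translates of~$I$. Then $H$ is special, $\Sigma\subseteq\Ind(H)$, and $\Z/p$ acts freely on $\Ind(H)$. Suppose that $\widetilde H_{s-1}(\Ind(H);\F)\ne0$ for some field~$\F$. Since $p\ne r+1,2r+1$, we get $rs\le p-2$ from \eqref{eq:alpha} and Lemma~\ref{lem:graph}(i).

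A graph with such homology has at least $2^s$ stable sets of size~$s$ (Meshulam \cite{Meshulam}). Indeed, for $s\ge1$ pass to a minimal induced subgraph with this homology. It has an edge, and by Mayer--Vietoris the links of both ends have homology in degree $s-2$. By induction each end lies in at least $2^{s-1}$ stable $s$-sets. On the other hand, the indicator vectors of the $p$ translates of $I$ form a basis, as in the proof of Lemma~\ref{lem:graph}. So a stable $s$-set is determined by the $p-rs$ translates that it misses, and
\[
2^s\le\binom{p}{p-rs}.
\]
This forces $rs\le(1-\eta)p$ for some $\eta>0$ that depends only on~$r$. Together with $rs\le p-2$ we obtain $rs\le(1-\frac\eta2)(p-1)$.

Let $n=r(d+1)+1$. If $d$ is large in terms of $r$ alone, then $sn\le(p-1)(d+1)$ for all such~$s$. By the K\"unneth formula $\Ind(H)^{*n}$ then has no cohomology in degrees $j\ge(p-1)(d+1)$, and Lemma~\ref{lem:ext} yields an equivariant map without zeros.
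\end{proof}

By the constraint method, the Birch bound on the whole simplex in dimension $d+1$ would imply $N_r(d,d+1)\le r(d+2)-1$. Theorem~\ref{thm:main} refutes this inequality with $(1-\delta)d$ in place of $d+1$, for every $\delta>0$. Our construction needs maps with finite fibers, and so it does not reach the skeleton of dimension $d+1$. We expect, but cannot prove, that the same list of multiplicities governs that case.

\begin{conjecture}
Let $r\ge2$. Then $N_r(d)\le r(d+1)-1$ holds for all $d\ge1$ if and only if $r$ or $r+1$ is a prime power or $2r+1$ is a prime.
\end{conjecture}

\end{document}
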